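\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Coh}{Coh}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathbf P}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\HH}{\mathrm H}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
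\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title{Purity for reductive torsors over ramified Henselian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(R,\m)$ be a Henselian regular local ring of residue characteristic $p$
with $p\in\m^2$. Suppose that the class of $p$ in $\m^2/\m^3$, viewed as a
quadratic form, contains a hyperbolic plane. We prove that a torsor under a
reductive $R$-group over the fraction field extends to $R$ as soon as it
extends in codimension one. This establishes the purity conjecture of
Colliot-Th\'el\`ene and Sansuc for these ramified rings, with no restriction on
the group, the dimension, or $p$. We prove the same for several classes of more
deeply ramified rings, and deduce a local--global principle for torsors.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a reductive group scheme over a regular local ring $(R,\m,k)$ with
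fraction field $K$. A $G$-torsor over $K$ is called \emph{unramified} if it
extends to a $G$-torsor over $R_\p$ for every prime $\p$ of height one. The ring
$R$ is called \emph{ramified} if it has mixed characteristic $(0,p)$ and
$p\in\m^2$. The following question of Colliot-Th\'el\`ene and Sansuc is now known
as their purity conjecture.

\begin{conjecture}[{\cite[Question 6.4]{CTS}, \cite[\S3.2]{problems}}]\label{conj}
Every unramified $G$-torsor over $K$ is the generic fiber of a $G$-torsor over $R$.
\end{conjecture}

Tori and rings of dimension at most two are treated in \cite[\S6]{CTS}. For
rings containing $\mathbf Q$, Panin \cite{panin} and Chernousov--Panin \cite{CP}
proved the conjecture for several classical groups and for type $G_2$. Panin and
Gaidai-Turlov \cite[Corollary 1.5]{PG} recently treated quadratic forms over
rings that are geometrically regular over a discrete valuation ring containing
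$1/2$. Each of these arguments in higher dimension is specific to its group. In
this paper we treat all reductive groups at once, over ramified rings.

If $R$ is ramified, the class of $p$ in $\m^2/\m^3=\Sym^2(\m/\m^2)$ is a
quadratic form on the tangent space. A quadratic form over $k$ \emph{contains a
hyperbolic plane} if it equals $x_1x_2+q'(x_3,\dots,x_n)$ in suitable
coordinates. Equivalently, it is nonzero and its projective quadric has a smooth
$k$-point. If $k$ is algebraically closed, this just says that the form is not
the square of a linear form.

\begin{theorem}\label{thm:main}
Let $R$ be a ramified Henselian regular local ring such that the class of $p$ in
$\m^2/\m^3$ contains a hyperbolic plane. Then Conjecture \ref{conj} holds for
every reductive group scheme over $R$.
\end{theorem}

The hypothesis places no bound on the singularities of $R$ over $\ZZ$. For
instance, it holds for
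\[
\ZZ_p[[u,v,x_1,\dots,x_n]]/(p-uv-g(x_1,\dots,x_n))
\]
with an arbitrary $g\in(x_1,\dots,x_n)^2$.

Conjecture \ref{conj} is the existence counterpart of the Grothendieck--Serre
conjecture, which predicts that the extension is unique. Both belong to the
circle of problems surveyed in \cite{problems}, which is also the origin of the
compactification conjecture proved by Nath \cite{nath}. The geometric methods
of that subject start from a scheme smooth over a field or a Dedekind ring. With
such methods Liu \cite{liu} has proved the Grothendieck--Serre conjecture in the
unramified case. For progress on related questions over ramified rings, see
\cite{guo2} and \cite{tursunbaev}. The Henselian case of Conjecture \ref{conj}
was singled out by Elmanto--Kulkarni--Wendt \cite{EKW} under the name
\emph{Nisnevich-local purity}. Unlike the Henselian case of the
Grothendieck--Serre conjecture, it is not settled by Hensel's lemma together
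with the case of dimension one, because the given torsor is not defined at the
closed point.

Our method also applies to rings in which $p$ has order greater than two. Let
$\Lambda$ be a complete regular local ring with residue field $k$, and let
$n\ge2$. Call $f\in\Lambda[[x_1,\dots,x_n]]$ \emph{admissible} if one of the
following holds:
\begin{itemize}
\item[(M)] $f=x_1^ax_2^b-s$ with $a\ge1$, $b\ge0$ and $s\in\m_\Lambda$;
\item[(Q)] the image of $f$ in $k[[x_1,\dots,x_n]]$ has order two, and its
initial form contains a hyperbolic plane.
\end{itemize}

\begin{theorem}\label{thm:relative}
Let $R$ be an excellent Henselian regular local ring whose completion is
isomorphic to $\Lambda[[x_1,\dots,x_n]]/(f)$, where $\dim\Lambda\le2$ and $f$ is
admissible. Then Conjecture \ref{conj} holds for every reductive group scheme
over $R$.
\end{theorem}

Here $\Lambda$ may be arbitrarily ramified. The theorem covers power series
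rings over $\Lambda$, and semistable rings with up to three branches, even when
the branches are given arbitrary multiplicities (Example \ref{ex}).

As an application, we obtain a local--global principle in which only the primes
of height one appear.

\begin{theorem}\label{thm:hasse}
Let $R$ be as in Theorem \ref{thm:main} or \ref{thm:relative}, and let $G$ be a
reductive group scheme over $R$. Isomorphism classes of unramified $G$-torsors
over $K$ are in natural bijection with $\HH^1(k,G)$. A $G$-torsor over $K$ is
trivial if it is trivial over the completion $K_\p$ for every prime $\p\subset R$
of height one.
\end{theorem}

The main difficulty is that an unramified torsor spreads out only to the
complement of a closed set $Z$ of codimension at least three, and the spread-out
torsor need not extend across $Z$. This happens already for vector bundles. We
make no attempt to remove $Z$. Instead, we write the completion of $R$ as the germ
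of a curve $u^av^b=s$ over a base $S$ over which $Z$ is finite. We compactify this
curve equivariantly for its $\mathbf G_m$-action and patch the torsor with a
constant one near infinity. The closure of the orbit of the generic point is then
a rational curve that avoids $Z$ and joins the given torsor to a constant one.

Globalizing a germ on a curve in this way is the formal patching of Harbater
\cite{harbater}. The use of a relative projective line to compare torsors is
borrowed from work on the Grothendieck--Serre conjecture, in particular
\cite{FP,CF}.

\begin{remark}
We do not prove Conjecture \ref{conj} in full. The proof uses that $R$ is
Henselian, and it needs a fibration of $\Spec\widehat R$ by germs of rational
curves, which we construct only for the rings above.
\end{remark}

\section{Unramified torsors}

\subsection{Standard results}
We use the following facts. The group $G$ is reductive over the ring in question.

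\begin{itemize}
\item[(F1)] Over a regular local ring of dimension two, every $G$-torsor on the
punctured spectrum extends to the whole spectrum \cite[Th\'eor\`eme 6.13]{CTS}.
\item[(F2)] Over a discrete valuation ring, a generically trivial $G$-torsor is
trivial \cite{nisnevich,guo1}.
\item[(F3)] Over a Henselian local ring, restriction to the residue field is
bijective on isomorphism classes of reductive groups, and on isomorphism classes
of $G$-torsors \cite[Expos\'e XXIV, 1.21 and 8.1]{sga3}.
\item[(F4)] Over a field $F$, the fibers of a $G$-torsor on $\PP^1_F$ at any two
$F$-points are isomorphic. This follows by twisting from
\cite[Corollaire 3.10]{gille}; see also \cite[\S3]{CF}.
\item[(F5)] Over a regular local ring, $G$ is a closed subgroup of some $\GL_r$
\cite[Corollary 3.2]{thomason}, and the quotient $\GL_r/G$ is an affine scheme
\cite[Theorem 9.4.1]{alper}.
\end{itemize}

\begin{lemma}\label{lem:residue}
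A generically trivial $G$-torsor over a regular local ring $R$ is trivial over
the residue field.
\end{lemma}

\begin{proof}
If $R$ is not a field, choose $x\in\m\setminus\m^2$. By (F2) for $R_{(x)}$, the
restriction of the torsor to $R/(x)$ is generically trivial. Now induct on the
dimension.
\end{proof}

\subsection{Restriction to regular curves}
In this subsection $R$ is any regular local ring.

\begin{lemma}\label{lem:codim3}
Let $\EE$ be a $G$-torsor on a nonempty open $U\subset\Spec R$ whose generic
fiber is unramified. Then $\EE$ extends to an open set whose complement has
codimension at least three.
\end{lemma}

\begin{proof}
Suppose that the complement of $U$ has a generic point $\p$ of height at most
two. Then $U\cap\Spec R_\p$ is the punctured spectrum of $R_\p$. The torsor $\EE$
extends from it to $\Spec R_\p$: by hypothesis if $\p$ has height one, and by (F1)
if $\p$ has height two. Since torsors are finitely presented, the extension
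spreads out to a neighborhood $U'$ of $\p$, and after shrinking $U'$ so does its
identification with $\EE$ over $U\cap U'$. Gluing extends $\EE$ to $U\cup U'$. As
$R$ is Noetherian, this process stops.
\end{proof}

In particular, every unramified torsor over $K$ is the generic fiber of a torsor
defined outside a closed set of codimension at least three.

\begin{lemma}\label{lem:curve}
Let $\EE$ be a $G$-torsor on an open $U\subset\Spec R$ whose complement has
codimension at least two. Let $\p\in U$ be a prime such that $R/\p$ is a discrete
valuation ring. Then the fiber of $\EE$ at $\p$ extends to a $G$-torsor over $R/\p$.
\end{lemma}

\begin{proof}
We induct on $\dim R$. If $\dim R=1$, then $U=\Spec R$. Otherwise $\p\ne0$. Since
$R/\p$ is regular, $\p$ contains an element $x\in\m\setminus\m^2$. By Lemma
\ref{lem:codim3} we may assume that the complement of $U$ has codimension at
least three. Its intersection with $\Spec R/(x)$ then has codimension at least
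two in $\Spec R/(x)$, and the induction hypothesis applies to $R/(x)$.
\end{proof}

\section{Torsors on a monomial curve}\label{sec:curve}

In this section $S$ is a complete regular local ring with residue field $k$, and
\[
R=S[[u,v]]/(u^av^b-s),\qquad a\ge1,\quad b\ge0,\quad s\in\m_S.
\]
We assume that $R$ is regular, and write $K=\Frac R$. The equation is nonzero
modulo $\m_S$, so $R$ is faithfully flat over $S$ and $\dim R=\dim S+1$. Our goal
is the following.

\begin{proposition}\label{prop:key}
Let $Z\subset\Spec R$ be a closed subset of codimension at least two such that
$Z\cap V(\m_SR)\subset\{\m\}$. Let $G$ be a reductive $R$-group and $\EE$ a
$G$-torsor on $U=\Spec R\setminus Z$. Then $\EE_K$ is the generic fiber of a
$G$-torsor over $R$.
\end{proposition}

\subsection{Preliminary reductions}
The rings $S$ and $R$ have the same residue field. By (F3) we may therefore assume
that $G$ is defined over $S$. Fix an embedding $G\subset\GL_r$ over $S$ as in (F5).

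Let $I\subset R$ be the ideal of $Z$. The ring $R/(I+\m_SR)$ has finite length, so
$R/I$ is finite over $S$ by completeness. Since $\dim R/I\le\dim R-2<\dim S$, the
map $S\to R/I$ is not injective. Fix a nonzero $h\in S$ in its kernel. Then
\[
\Spec R[1/h]\subset U,
\]
and $h$ is invertible in $K$.

\subsection{A compactification}
Write $u=U_1/U_0$ and $v=V_1/V_0$ for the coordinates on $\PP^1_S\times_S\PP^1_S$,
and set
\[
C=\{U_1^aV_1^b=s\,U_0^aV_0^b\}\subset\PP^1_S\times_S\PP^1_S.
\]
The reduced closed fiber of $C$ consists of the projective line $u=0$ and, if
$b\ge1$, the projective line $v=0$. Let $o$ be the point $u=v=0$ of the closed
fiber. Then $R=\widehat\OO_{C,o}$. The open subscheme
\[
C'=C\cap\{U_1V_0+U_0V_1\ne0\}
\]
is affine, and its closed fiber is $C_k\setminus\{o\}$. Let $B$ and $B_0$ be the
$\m_S$-adic completions of $\OO(C')$ and of $R[1/(u+v)]$, respectively. Both are
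Noetherian. For each $j\ge1$, the scheme $\Spec B_0/\m_S^jB_0$ is the punctured
spectrum of $R/\m_S^jR$, so it maps to $C'$. This gives a homomorphism $B\to B_0$.
The two morphisms $\Spec B_0\to C$, through $\Spec B$ and through $\Spec R$,
coincide.

The morphism
\begin{equation}\label{eq:cover}
\Spec B\sqcup\Spec R\longrightarrow C
\end{equation}
is flat, and its image contains the closed fiber. Since $C$ is proper over $S$,
every point of $C$ specializes into the closed fiber. Hence \eqref{eq:cover} is
faithfully flat.

\begin{lemma}\label{lem:patch}
Pullback gives an equivalence of categories
\[
\Coh(C)\xrightarrow{\ \sim\ }\Coh(B)\times_{\Coh(B_0)}\Coh(R).
\]
Moreover, let $\sigma$ be a section of an ample line bundle $L$ on $C$, and let
$\Omega$ be the affine open where $\sigma$ does not vanish. Writing $\Omega_B$,
$\Omega_R$, $\Omega_{B_0}$ for its preimages, we have
\[
\OO(\Omega)=\OO(\Omega_B)\times_{\OO(\Omega_{B_0})}\OO(\Omega_R).
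\]
\end{lemma}

\begin{proof}
Modulo $\m_S^j$, the first assertion is formal gluing at the closed point $o$ of
the Noetherian scheme $C\otimes_SS/\m_S^j$; see \cite[Proposition 4.2]{FR} or
\cite[Tag 05ES]{stacks}. These equivalences are compatible as $j$ varies. By
Grothendieck's existence theorem \cite[Th\'eor\`eme 5.1.4]{ega}, a coherent sheaf on
$C$ is the same as a compatible system of coherent sheaves modulo the $\m_S^j$. The
same holds over $B$, $R$ and $B_0$, which are Noetherian and $\m_S$-adically
complete. This proves the first assertion.

Full faithfulness gives
\[
\Gamma(C,L^{\otimes m})=\Gamma(B,L^{\otimes m})\times_{\Gamma(B_0,L^{\otimes m})}\Gamma(R,L^{\otimes m})
\]
for every $m$. Take the colimit along multiplication by $\sigma$. Filtered colimits
commute with fiber products, so the second assertion follows.
\end{proof}

\subsection{Patching}
We first show that $\EE$ is constant on each component of $\Spec B_0$.

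\begin{lemma}\label{lem:annulus}
The morphism $\Spec B_0\to\Spec R$ factors through $U$. There is a $G$-torsor $M$
over $B$ such that $M_{B_0}\simeq\EE_{B_0}$ and such that, on each connected
component of $\Spec B$, the torsor $M$ is pulled back from $S$.
\end{lemma}

\begin{proof}
The ideal $I+\m_SR$ contains a power of $u+v$, which is a unit in $B_0$. Also
$\m_SB_0$ lies in the Jacobson radical of $B_0$. Thus $IB_0=B_0$, which is the first
claim.

Suppose that $b\ge1$. Consider the primes $\p_1=(\m_S,u)$ and $\p_2=(\m_S,v)$ of
$R$. They lie in $U$, and their quotient rings are $k[[v]]$ and $k[[u]]$. By Lemma
\ref{lem:curve}, the fiber of $\EE$ at $\p_i$ extends to $R/\p_i$. Applying (F3) to
$R/\p_i$ and to $S$, we see that this extension is pulled back from a $G$-torsor
$M_i$ over $S$.

The reduced closed fiber of $\Spec B$ is the disjoint union of $\Spec k[1/v]$ and
$\Spec k[1/u]$. By completeness, $\Spec B$ has two corresponding connected
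components. Let $M$ be the pullback of $M_1$ on the first and of $M_2$ on the
second. If $J$ denotes the radical of $\m_SB_0$, then
\[
B_0/J=k((v))\times k((u)),
\]
and $M$ and $\EE$ are isomorphic over this ring by construction. The scheme
$\Isom_G(M_{B_0},\EE_{B_0})$ is smooth and affine over $B_0$, and $B_0$ is
$J$-adically complete. So the isomorphism lifts to $B_0$.

If $b=0$, there is only the prime $\p_1$, the scheme $\Spec B$ is connected, and
$B_0/J=k((v))$. The same argument applies.
\end{proof}

Fix $M$ and an isomorphism $\theta\colon M_{B_0}\simeq\EE_{B_0}$ as in the lemma. Since
$\EE$ is not defined on all of $\Spec R$, we cannot patch the two torsors directly.
We patch coherent sheaves first, and recover the $G$-structure after inverting $h$.

\begin{lemma}\label{lem:global}
There is a $G$-torsor $\FF$ on $C[1/h]$ whose pullbacks to $R[1/h]$ and $B[1/h]$ are
isomorphic to $\EE$ and $M$, respectively.
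\end{lemma}

\begin{proof}
The embedding $G\subset\GL_r$ attaches vector bundles of rank $r$ to $\EE$ and $M$.
Extend the first from $U$ to a finite $R$-module $N_R$, and call the second $N_B$.
As $\Spec B_0$ maps into $U$, the isomorphism $\theta$ induces an isomorphism
$N_B\otimes_BB_0\simeq N_R\otimes_RB_0$. By Lemma \ref{lem:patch}, these data come
from a coherent sheaf $\NN$ on $C$. Its pullbacks to $B$ and to $R[1/h]$ are locally
free of rank $r$. By descent along \eqref{eq:cover}, $\NN$ is locally free of rank
$r$ on $C[1/h]$.

Let
\[
Y=\Isom(\OO^{\oplus r},\NN)/G\longrightarrow C[1/h]
\]
be the scheme of reductions of $\NN$ to $G$. It is Zariski locally isomorphic to
$\GL_r/G$, so it is affine over $C[1/h]$. The torsors $\EE$ and $M$ give sections of
$Y$ over $R[1/h]$ and $B[1/h]$. These agree over $B_0[1/h]$, because $\theta$ is an
isomorphism of $G$-torsors.

Now $C[1/h]$ is covered by the affine opens $\Omega$ attached to the four sections
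$\sigma=hU_iV_j$ of $\OO(1,1)$. Over each of them, our sections are
$\OO(\Omega)$-algebra maps from $\OO(Y_\Omega)$ to $\OO(\Omega_R)$ and to
$\OO(\Omega_B)$ that agree in $\OO(\Omega_{B_0})$. By Lemma \ref{lem:patch} they come
from a section of $Y$ over $\Omega$. These sections agree on overlaps, since
\eqref{eq:cover} is faithfully flat. The resulting section of $Y$ over $C[1/h]$
defines $\FF$.
\end{proof}

\subsection{Moving the generic point to infinity}

\begin{proof}[Proof of Proposition \ref{prop:key}]
The element $v\in R$ is nonzero, since $R/(\m_S,u)=k[[v]]$. Hence the formula
\[
t\longmapsto\bigl((U_0:U_1),(V_0:V_1)\bigr)=\bigl((1:t^bu),\,(t^a:v)\bigr)
\]
defines an $S$-morphism $\mathbf A^1_K\to\PP^1_S\times_S\PP^1_S$. It lands in $C$,
because $(t^bu)^av^b=s\,t^{ab}$. Since $C$ is proper and $h$ is invertible in $K$, it
extends to an $S$-morphism
\[
\varphi\colon\PP^1_K\longrightarrow C[1/h].
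\]
We compute two fibers of the torsor $\varphi^*\FF$.

The point $\varphi(1)$ is the composite $\Spec K\to\Spec R\to C$. By Lemma
\ref{lem:global}, the fiber at $1$ is $\EE_K$.

The point $\varphi(0)$ comes from the $R$-point $c=((1:u_0),(0:1))$ of $C$, where
$u_0=0$ if $b\ge1$ and $u_0=u$ if $b=0$. The form $U_1V_0+U_0V_1$ takes the value $1$
at $c$, so $c$ corresponds to an $S$-algebra map $\OO(C')\to R$. As $R$ is
$\m_S$-adically complete, this map extends to $B\to R$. By Lemma \ref{lem:global},
the fiber at $0$ is $(M\otimes_BR)_K$.

By (F4) the two fibers are isomorphic. Thus $\EE_K$ is the generic fiber of
$M\otimes_BR$.
\end{proof}

\section{Proof of Theorem \ref{thm:relative}}

\subsection{Slicing}
We need the usual normal form for a deformation of a split node, which is valid in
every characteristic.

\begin{lemma}\label{lem:morse}
Let $S$ be a complete Noetherian local ring, and let $f\in S[[x,y]]$ be congruent to
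$xy$ modulo $\m_SS[[x,y]]+(x,y)^3$. Then there are $u,v$ with $S[[x,y]]=S[[u,v]]$,
and $s\in\m_S$, such that $f=uv-s$.
\end{lemma}

\begin{proof}
Let $\n$ be the maximal ideal of $S[[x,y]]$, and put
$\mathrm F^j=\sum_{3i+l\ge j}\m_S^i\n^l$. Suppose that
\[
f=uv-s+\varepsilon,\qquad u-x,\ v-y\in\mathrm F^2,\quad s\in\m_S,\quad
\varepsilon\in\mathrm F^j,
\]
with $j\ge3$. By hypothesis this holds for $j=3$ with $(u,v,s)=(x,y,0)$. We have
$S[[x,y]]=S[[u,v]]$, so we can write $\varepsilon=c+u\alpha+v\beta$ with
$c\in S\cap\mathrm F^j$ and $\alpha,\beta\in\mathrm F^{j-1}$. Then
\[
f=(u+\beta)(v+\alpha)-(s-c)-\alpha\beta,
\]
and $\alpha\beta\in\mathrm F^{2j-2}\subset\mathrm F^{j+1}$. The filtration defines
the $\n$-adic topology, so the iteration converges.
\end{proof}

The next statement has no restriction on the dimension of $\Lambda$.

\begin{proposition}\label{prop:anybase}
Let $R=\Lambda[[x_1,\dots,x_n]]/(f)$ be regular, with $f$ admissible, and let $G$ be
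a reductive $R$-group. Let $Z\subset\Spec R$ be a closed subset of codimension at
least two that contains no generic point of $V(\m_\Lambda R)$. Then the generic fiber
of any $G$-torsor on $\Spec R\setminus Z$ is the generic fiber of a $G$-torsor over $R$.
\end{proposition}

\begin{proof}
In case (Q), make a linear change of variables so that the initial form of $f$
modulo $\m_\Lambda$ is $x_1x_2+q'(x_3,\dots,x_n)$.

The closed fiber $V(\m_\Lambda R)$ is a hypersurface in $\Spec k[[x_1,\dots,x_n]]$, of
pure dimension $n-1$. Hence $Z_0=Z\cap V(\m_\Lambda R)$ has dimension at most $n-2$.
We choose successively
\[
t_i\in x_i+(x_1,\dots,x_n)^2\subset\Lambda[[x_1,\dots,x_n]],\qquad i=3,\dots,n,
\]
such that $t_i$ does not vanish identically on any positive-dimensional component of
$Z_0\cap V(t_3,\dots,t_{i-1})$. This is possible by the coset form of prime avoidance
\cite[Theorem 124]{kaplansky}, because the prime of such a component does not contain
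$(x_1,\dots,x_n)^2$. Each step lowers the dimension as long as it is positive.
Therefore
\[
Z_0\cap V(t_3,\dots,t_n)\subset\{\m\}.
\]

Put $S=\Lambda[[t_3,\dots,t_n]]$. Then $\Lambda[[x_1,\dots,x_n]]=S[[x_1,x_2]]$ and
$Z\cap V(\m_SR)\subset\{\m\}$. In case (M) we have
$R=S[[x_1,x_2]]/(x_1^ax_2^b-s)$. In case (Q), the series $f$ is congruent to $x_1x_2$
modulo $\m_S$ and $(x_1,x_2)^3$, so $R=S[[u,v]]/(uv-s)$ by Lemma \ref{lem:morse}. In
both cases Proposition \ref{prop:key} applies.
\end{proof}

\subsection{Descent from the completion}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
Let $E$ be an unramified $G$-torsor over $K$. By Lemma \ref{lem:codim3}, it is the
generic fiber of a torsor defined outside a closed set of codimension at least three.
The preimage $Z$ of this set in $\Spec\widehat R$ also has codimension at least three.
Since $\widehat R$ is flat over $\Lambda$, the generic points of
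$V(\m_\Lambda\widehat R)$ have height $\dim\Lambda\le2$. So they do not lie in $Z$.

By Proposition \ref{prop:anybase}, the pullback of $E$ to
$\widehat K=\Frac\widehat R$ extends to $\widehat R$. By (F3), this extension is the
pullback of a $G$-torsor $M$ over $R$. Thus the affine $K$-scheme of finite type
\[
T=\Isom_G(E,M_K)
\]
has a $\widehat K$-point. It remains to find a $K$-point.

There are a finitely generated $R$-subalgebra $A\subset\widehat R$ and a nonzero
$\delta\in A$ such that our point is defined over $A[1/\delta]\otimes_RK$. Choose $N$
with $\delta\notin\m^N\widehat R$. As $R$ is excellent and Henselian, Artin--Popescu
approximation \cite[Tag 07QY]{stacks} gives an $R$-algebra map $A\to R$ that agrees
with the inclusion $A\subset\widehat R$ modulo $\m^N$. It sends $\delta$ to a nonzero
element. It therefore extends to $A[1/\delta]\otimes_RK\to K$, and $T(K)$ is nonempty.
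\end{proof}

\begin{example}\label{ex}
Taking $f=x_1$ shows that Theorem \ref{thm:relative} applies when $\widehat R$ is a
power series ring, in at least one variable, over any complete regular local ring of
dimension at most two.

Next let $V$ be a complete discrete valuation ring with uniformizer $\pi$, and let
\[
\widehat R=V[[x_1,\dots,x_d]]/(x_1^ax_2^bx_3^c-\pi),\qquad d\ge3,\quad a\ge1,\quad b,c\ge0.
\]
The ring $\Lambda=V[[y,x_3]]/(yx_3^c-\pi)$ is regular of dimension two, and
\[
\widehat R=\Lambda[[x_1,x_2,x_4,\dots,x_d]]/(x_1^ax_2^b-y).
\]
So the theorem applies, even if the residue characteristic divides $a$, $b$ and $c$.
\end{example}

\section{Proof of Theorem \ref{thm:main}}

By hypothesis, $R$ has a regular system of parameters $x_1,\dots,x_d$ for which
\begin{equation}\label{eq:p}
p=x_1x_2+\sum_{i,j\ge3}c_{ij}x_ix_j+\sum_{i,j,l}c_{ijl}x_ix_jx_l
\qquad\text{with } c_{ij},c_{ijl}\in R.
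\end{equation}

\subsection{The excellent case}
Let $\Lambda$ be a Cohen ring of $k$. The Cohen structure theorem gives a surjection
$\Lambda[[x_1,\dots,x_d]]\to\widehat R$. Lift the coefficients in \eqref{eq:p}, so that
its right side becomes a series $g\in(x_1,\dots,x_d)^2$, and put $f=g-p$. The quotient
by $f$ is a regular local ring of dimension $d$ that surjects onto $\widehat R$, so it
equals $\widehat R$. The series $f$ is admissible of type (Q). If $R$ is excellent,
Theorem \ref{thm:relative} now gives the result.

\subsection{The general case}
By a theorem of Popescu \cite{popescu}, every regular local ring is a filtered colimit
of regular local rings essentially of finite type over $\ZZ$. Localizing these at the
preimages of $\m$ and Henselizing, we write $R=\varinjlim R_\alpha$, where the
$(R_\alpha,\m_\alpha)$ are excellent Henselian regular local rings and all maps are
local.

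For large $\alpha$, the $x_i$ lift to $\m_\alpha$ and an identity \eqref{eq:p} holds in
$R_\alpha$. The lifts are linearly independent in $\m_\alpha/\m_\alpha^2$, because their
images in $\m/\m^2$ are. Hence $R_\alpha$ satisfies the hypothesis of Theorem
\ref{thm:main}, and the theorem holds for it by the excellent case.

Let $E$ be an unramified $G$-torsor over $K$. By Lemma \ref{lem:codim3}, $E$ is the
generic fiber of a torsor $\EE$ on $D(g_1)\cup D(g_2)$ for some regular sequence
$g_1,g_2$ in $\m$. For large $\alpha$, the elements $g_1,g_2$ lift to $R_\alpha$, the
group $G$ descends to a reductive $R_\alpha$-group, and $\EE$ descends to a torsor
$\EE_\alpha$ on $D(g_1)\cup D(g_2)\subset\Spec R_\alpha$. The lifts of $g_1,g_2$ have no
common prime factor in the factorial ring $R_\alpha$, since its image would be a nonunit
dividing both in $R$. So the generic fiber of $\EE_\alpha$ is unramified. It is
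therefore the generic fiber of a torsor $M$ over $R_\alpha$.

Let $\mathfrak q$ be the kernel of $R_\alpha\to R$. This prime lies in
$D(g_1)\cup D(g_2)$. Over the regular local ring $(R_\alpha)_{\mathfrak q}$, the scheme
$\Isom_G(M,\EE_\alpha)$ is a generically trivial torsor under the reductive group
$\operatorname{Aut}_G(M)$. By Lemma \ref{lem:residue} it has a point over the residue
field of $\mathfrak q$, which is a subfield of $K$. Hence $E\simeq M_K$, and $E$ is the
generic fiber of $M_R$. \qed

\section{A local--global principle}

\begin{proof}[Proof of Theorem \ref{thm:hasse}]
Over any Henselian regular local ring, Lemma \ref{lem:residue} and (F3) show that a
generically trivial torsor under a reductive group is trivial. By twisting,
$\HH^1(R,G)\to\HH^1(K,G)$ is injective. Its image is the set of unramified classes, by
Theorem \ref{thm:main} or \ref{thm:relative}. Since $\HH^1(R,G)\simeq\HH^1(k,G)$ by
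(F3), the first assertion follows.

Now let $E$ be a $G$-torsor over $K$ that is trivial over $K_\p$ for every $\p$ of
height one. Formal gluing \cite[Tag 05ES]{stacks} of $E$ with the trivial torsor over
$\widehat{R_\p}$ extends $E$ to $R_\p$. So $E$ is unramified, and $E=M_K$ for a
$G$-torsor $M$ over $R$.

Choose $x\in\m\setminus\m^2$ and put $\p=(x)$. By (F2), $M$ is trivial over
$\widehat{R_\p}$, and hence over the fraction field of $R/(x)$. By Lemma
\ref{lem:residue} for $R/(x)$, it is trivial over $k$. By (F3) it is trivial over $R$,
and so $E$ is trivial.
\end{proof}

\end{document}
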